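\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Almost monotonicity of $L^2$ estimates]
{Almost monotonicity of $L^2$ estimates in all bidegrees on complete
K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that shrinking a complete K\"ahler metric by a factor at most $K$
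lowers the gap of the $\db$-Laplacian, on forms of all bidegrees, by a factor at
most $CK^\varepsilon$. Here $\varepsilon>0$ is arbitrary and $C$ depends only on
$\varepsilon$ and the dimension. A similar comparison holds for the whole positive
spectrum. As a consequence, no degeneration of the form $\beta+t\omega$ on a
compact K\"ahler manifold has polynomially small eigenvalues.
\end{abstract}

\maketitle

\section{Introduction and main results}

The freedom to change the K\"ahler metric is a basic tool in the $L^2$ theory of
the $\db$ equation. For $(n,q)$-forms on an $n$-dimensional manifold it comes from
a pointwise inequality of Demailly \cite{Dem82}: the $L^2$ norm of such a form
decreases when the metric increases. This is what allows Zhou and Zhu
\cite[Lemma 2.1]{ZZ} to work with non complete metrics, outside analytic sets, in
their optimal $L^2$ extension theorem on weakly pseudoconvex K\"ahler manifolds.
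That theorem has since been extended to cohomology classes of type $(n,q)$
\cite{MQZZ}, and it is an ingredient in the proof of the invariance of plurigenera
for K\"ahler families \cite{LPWZ}.

In a general bidegree there is no such pointwise inequality. This is a main reason
why $L^2$ Hodge theory for degenerate metrics, as envisaged in \cite{CGM}, is much
less developed. If two metrics differ by a factor at most $K$, a comparison of norms
controls the eigenvalues only up to a power of $K$ (see \cite{Dod}). More is known
for forms of bidegree $(n,q)$ (\cite{PS}, \cite{Rup}, \cite{Bei}), for functions
(\cite{GPSS}, \cite{GT}), and for adiabatic limits of submersions (\cite{MM},
\cite{Dai}, \cite{For}, combined with \cite{Del}).

In this paper, we show that a monotonicity nevertheless holds in all bidegrees. It
concerns the spectrum instead of the norms, and it holds up to an arbitrarily small
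power of $K$. No bound on the curvature, the volume or the topology is needed.

We fix the notation first.

\begin{definition}
Let $(X,\omega)$ be a complete K\"ahler manifold and $F$ be a flat Hermitian vector
bundle on $X$. Let $\Delta_\omega=\db\db^*+\db^*\db$ act on the $F$-valued $L^2$
forms of all bidegrees. For $\lambda>0$ we put
\[
\nu_\omega(\lambda)=\rk\mathbf 1_{(0,\lambda]}(\Delta_\omega)
\in\{0,1,\dots,+\infty\}.
\]
If $X$ is compact, $\lambda_1(\omega)\le\lambda_2(\omega)\le\cdots$ denote the
positive eigenvalues, repeated according to multiplicity.
\end{definition}

\begin{thm}[The main theorem]\label{t:main}
For every $n\ge1$ and $\varepsilon>0$ there is a constant $C=C(n,\varepsilon)$ with
the following property. Let $X$ be an $n$-dimensional complex manifold, $F$ be a
flat Hermitian vector bundle on $X$, and $\omega$, $\omega'$ be complete K\"ahler
metrics such that
\[
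K^{-1}\omega\le\omega'\le\omega
\]
for some $K\ge1$. Then
\begin{equation}\label{e:main}
\nu_{\omega'}(\lambda)\le CK^\varepsilon\,\nu_\omega(CK^\varepsilon\lambda)
\qquad\text{for all }\lambda>0.
\end{equation}
In particular, if $X$ is compact, then
$\lambda_1(\omega')\ge C^{-1}K^{-\varepsilon}\lambda_1(\omega)$.
\end{thm}

\begin{cor}\label{c:dbar}
In Theorem \ref{t:main}, assume that $\Delta_\omega$ has no spectrum in
$(0,\lambda_0)$. Then for every $(p,q)$ and every $F$-valued $(p,q)$-form $g$ in the
$L^2$ closure of the range of $\db$, there is a solution of $\db u=g$ with
\[
\int_X|u|^2_{\omega'}dV_{\omega'}\le\frac{CK^\varepsilon}{\lambda_0}
\int_X|g|^2_{\omega'}dV_{\omega'}.
\]
\end{cor}

\begin{cor}\label{c:adiabatic}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and $\beta$ be a
smooth closed semi-positive $(1,1)$-form. For every $\varepsilon>0$ there is $c>0$
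such that
\[
\lambda_j(\beta+t\omega)\ge c\,t^\varepsilon j^{1/n}
\qquad(0<t\le1,\ j\ge1).
\]
\end{cor}

\begin{cor}\label{c:singular}
Let $V\subset\mathbb P^N$ be a singular projective variety with the Fubini--Study
metric, and $\mu:X\to V$ be a projective resolution which is an isomorphism over
$V_{\rm reg}$. Put $V_r=\{\operatorname{dist}(\cdot,V_{\rm sing})\ge r\}$. For every
$\varepsilon>0$ there is $C$ such that the following holds for $0<r\le1$. If $g$ is
a smooth $(p,q)$-form supported in $V_r$ and $\mu^*g$ is $\db$-exact on $X$, then
$\db u=g$ has a solution on $V_{\rm reg}$ with
\[
\int_{V_r}|u|^2dV\le Cr^{-\varepsilon}\int_{V_r}|g|^2dV .
\]
\end{cor}

\begin{remark}
The K\"ahler condition is essential. A primary Kodaira surface has invariant
$(1,0)$-forms with $d\varphi_1=0$ and $d\varphi_2=\varphi_1\wedge\bar\varphi_1$. For
the Hermitian metric
$i\varphi_1\wedge\bar\varphi_1+K^{-1}i\varphi_2\wedge\bar\varphi_2$, the form
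$\varphi_2$ is an eigenform with eigenvalue $K^{-1}$. Moreover, $\varepsilon$ cannot
be negative, as one sees by shrinking one factor of
$\mathbb P^1\times\mathbb P^1$.
\end{remark}

\begin{remark}
Let $\beta$ be the pull-back of a K\"ahler form by a holomorphic map. If the map is
a submersion, the polynomially small eigenvalues of $\beta+t\omega$ correspond to
the higher differentials of the Leray spectral sequence (\cite{MM}, \cite{Dai},
\cite{For}), and these vanish by the theorem of Blanchard and Deligne \cite{Del}.
Corollary \ref{c:adiabatic} allows arbitrary singular fibres, and also forms $\beta$
that do not come from any map. It may be viewed as a spectral counterpart of the
decomposition theorem, which we do not use.
\end{remark}

\begin{remark}
We do not know whether the factor $K^\varepsilon$ can be removed, and our constant
$C$ is not effective. Because of this factor, the solution in Corollary
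\ref{c:singular} depends on $r$, and the conjecture of Cheeger, Goresky and
MacPherson \cite{CGM} is not settled here. We also do not treat curved bundles. For
functions, \cite{GPSS} and \cite{GT} give bounds without loss, under assumptions on
the K\"ahler class and the volume form.
\end{remark}

\begin{remark}
The proof joins $\omega'$ to $\omega$ by a ray of K\"ahler metrics. It is known that
cohomology carries a nilpotent orbit of Hodge structures along such a ray
(\cite{Cat}, \cite{dCM}), that nilpotent orbits are governed by Nahm's equations
(\cite{Sch}, \cite{Kro}), and that the Lefschetz theorems have analogues for
$\partial\db$-exact forms (\cite{Kun}). We add two facts. The resolvent
$\lambda(\Delta+\lambda)^{-1}$ is superharmonic with respect to the Nahm data of a
nilpotent orbit of infinite rank. Positive superharmonic operators satisfy a Harnack
inequality which is independent of the rank. The use of entropy for the second fact
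is borrowed from the theory of random walks \cite{KV}.
\end{remark}

Section \ref{s:lemmas} collects some standard material. Section \ref{s:key} contains
two key propositions, which belong to operator theory. They are applied in Section
\ref{s:proof} to prove Theorem \ref{t:main} and its corollaries.

\section{Some results used in the proof of Theorem \ref{t:main}}\label{s:lemmas}

We write $\partial+\db$ for the flat connection of $F$, $\cD$ for the smooth
compactly supported $F$-valued forms, and $W$ for the $L^2$ forms. As usual,
$L=\omega\wedge\bullet$ and $\Lambda=L^*$.

\begin{lem}[{\cite[Chapters VI and VII]{DemBook}, \cite{Che}}]\label{l:kahler}
Let $(X,\omega)$ be a complete K\"ahler manifold and $F$ be flat Hermitian. On
$\cD$, the operator $\partial$ anticommutes with $\db$ and $\db^*$, the operator $L$
commutes with $\partial$ and $\db$, and
\[
[\Lambda,\partial]=i\db^*,\qquad[L,\db^*]=-i\partial,\qquad
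\Delta=\partial\partial^*+\partial^*\partial.
\]
The Laplacian commutes with $L$, $\partial$, $\db$ and their adjoints, and $\cD$ is
a core for every power of $\Delta$.
\end{lem}

Let $W_0=(\ker\Delta)^\perp$. On $W_0$ put $\sigma=\partial\Delta^{-1/2}$ and
$\tau=\db\Delta^{-1/2}$. By Lemma \ref{l:kahler} these are bounded operators which
commute with $\Delta$, the operator $\sigma$ anticommutes with $\tau$ and $\tau^*$,
and
\[
\sigma^2=\tau^2=0,\qquad
\sigma\sigma^*+\sigma^*\sigma=\tau\tau^*+\tau^*\tau=1 .
\]
Thus $\sigma^*\sigma$ and $\tau^*\tau$ are commuting projections. Let $W_1$ be the
intersection of their ranges, and $\Pi$ be the orthogonal projection of $W$ onto
$W_1$.

\begin{lem}\label{l:decomp}
Let $Z=\overline{\partial\cD}$ and $B=\overline{\partial\db\cD}$.
\begin{enumerate}
\item[$(i)$] There is an orthogonal decomposition
$W_0=W_1\oplus\sigma W_1\oplus\tau W_1\oplus\sigma\tau W_1$, and
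$\nu_\omega(\lambda)=4\rk\mathbf 1_{(0,\lambda]}(\Delta|_{W_1})$.
\item[$(ii)$] The space $Z\ominus B$ is invariant under $L$ and $\Lambda$.
\item[$(iii)$] The map $[\partial y]\mapsto\Delta^{1/2}\Pi y$ $(y\in\cD)$ extends to
a unitary map $Z/B\to W_1$, and $\|[\partial y]\|=\|\Delta^{-1/2}\partial\db y\|$.
\end{enumerate}
\end{lem}

\begin{proof}
The four summands are the joint eigenspaces of $\sigma^*\sigma$ and $\tau^*\tau$.
The maps $\sigma$, $\tau$, $\sigma\tau$ are isometric on $W_1$ and commute with
$\Delta$. This gives $(i)$. Since $\Delta^{1/2}\cD$ and $\Delta\cD$ are dense in
$W_0$, we have $Z=\sigma W_1\oplus\sigma\tau W_1$ and $B=\sigma\tau W_1$. Hence
\[
Z\ominus B=\sigma W_1=\ker\sigma\cap\ker\tau^* .
\]
Now $(ii)$ follows from $[L,\sigma]=[\Lambda,\tau^*]=0$, $[L,\tau^*]=-i\sigma$ and
$[\Lambda,\sigma]=i\tau^*$. The component of $\partial y$ in $\sigma W_1$ is
$\sigma\Delta^{1/2}\Pi y$, and $\partial\db y=\sigma\tau\Delta\Pi y$. This gives
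$(iii)$.
\end{proof}

\begin{lem}\label{l:pointwise}
Let $\omega_s$ be a family of Hermitian metrics with $d\omega_s/ds=\alpha_s$, where
$0\le\alpha_s\le\omega_s$ and $\alpha_s$ has rank at most $n$. Put
$E=\alpha_s\wedge\bullet$ and $N=[E,\Lambda]$. Then $\|E\|\le n$, $\|N\|\le n$, and
\[
\frac d{ds}\langle x,y\rangle_s=-\langle Nx,y\rangle_s,\qquad[N,\Lambda]=-2E^*,
\]
where $\langle\ ,\ \rangle_s$ is the $L^2$ inner product of $\omega_s$.
\end{lem}

\begin{proof}
At a point, write $\omega_s=i\sum e_j\wedge\bar e_j$ and
$\alpha_s=i\sum\mu_je_j\wedge\bar e_j$ with $0\le\mu_j\le1$. Let
$L_j=ie_j\wedge\bar e_j\wedge\bullet$, $\Lambda_j=L_j^*$ and $H_j=[L_j,\Lambda_j]$.
These form commuting $\mathfrak{sl}_2$-triples. So $E=\sum\mu_jL_j$,
$N=\sum\mu_jH_j$ and $[N,\Lambda]=-2\sum\mu_j\Lambda_j$. The operator $H_j$
multiplies $e_I\wedge\bar e_J$ by $\mathbf 1_I(j)+\mathbf 1_J(j)-1$. The logarithmic
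derivative of $|e_I\wedge\bar e_J|^2dV$ is
$\sum\mu_j(1-\mathbf 1_I(j)-\mathbf 1_J(j))$, which proves the remaining formula.
\end{proof}

\begin{lem}\label{l:su2}
Let $A_1,A_2,A_3$ be self-adjoint operators of norm at most $M$ on a Hilbert space,
with $[A_1,A_2]=iA_3$ and its cyclic permutations. Then every vector lies in an
invariant subspace of dimension at most $(2M+1)^3$.
\end{lem}

\begin{proof}
The triple integrates to a unitary representation of $SU(2)$. Its irreducible
constituents have dimension $d\le2M+1$. By the Peter--Weyl theorem, a cyclic
representation contains the one of dimension $d$ at most $d$ times.
\end{proof}

Let $\cF=\bigoplus_{k\ge0}\mathbb C^{8^k}$ be the Hilbert direct sum. Let $\cN$ be
multiplication by $k$ on the $k$-th summand, and $Q_m$ be the projection onto the
summands with $k\le m$. A \emph{state} is a positive operator $\rho$ of trace one.
If $p_1\ge p_2\ge\cdots$ are its eigenvalues, its entropy is
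$\ent\rho=\sum p_i\log(1/p_i)$. The trace norm is denoted by $\|\cdot\|_1$.

\begin{lem}\label{l:entropy}
For every $b>0$, the set of states on $\cF$ with $\tr(\rho\cN^2)\le b$ is compact in
the trace norm, and $\ent$ is finite and continuous on it.
\end{lem}

\begin{proof}
The set is closed. We have $\tr((1-Q_m)\rho)\le b/m^2$, and hence
$\|\rho-Q_m\rho Q_m\|_1\le2\sqrt b/m$. This gives compactness. The $i$-th smallest
eigenvalue of $\cN$ is at least $\log_8i-1$. By Ky Fan's principle,
$\sum p_i\log^2i\le b'$, where $b'$ depends only on $b$. Separating the cases
$p_i\ge i^{-2}$ and $p_i<i^{-2}$, we get for $R\ge2$
\[
\sum_{i>R}p_i\log\frac1{p_i}\le\frac{2b'}{\log R}+\sum_{i>R}\frac{2\log i}{i^2}.
\]
So the series for $\ent$ converges uniformly, and each $p_i$ is continuous in $\rho$.
\end{proof}

\section{Key propositions used to compare the two metrics}\label{s:key}

A prime on an operator or a function denotes $d/ds$. Unless otherwise stated,
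regularity in $s$ refers to the operator norm.

\begin{definition}
A \emph{Nahm triple of size $M$} on a Hilbert space $\cH$ consists of smooth families
$A_1(s),A_2(s),A_3(s)$ $(s\ge0)$ of self-adjoint operators of norm at most $M$ with
\begin{equation}\label{e:nahm}
A_j'=A_j+i[A_k,A_l]\qquad\text{for }(j,k,l)\text{ a cyclic permutation of }(1,2,3).
\end{equation}
For a family of operators $G(s)$ we put
\[
\delta_jG=[A_j,G],\qquad\cL=\sum_j\delta_j^2,\qquad\Box G=G''-G'-\cL G .
\]
\end{definition}

The operator $\Box$ commutes with taking adjoints, and
\begin{equation}\label{e:leibniz}
\Box(GH)=(\Box G)H+G\,\Box H+2G'H'-2\sum_j(\delta_jG)(\delta_jH).
\end{equation}

\begin{definition}
Let $V$ be a Banach space with a smooth family of inner products $h_s$ $(s\ge0)$
defining its topology. Let $E=e^sE_0$ with $E_0$ a bounded operator, and define $N$
by $h_s'=-h_s(N\cdot,\cdot)$. We call $(V,h_s,E)$ a \emph{harmonic family of size
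$M$} if $\|E\|\le M$, $\|N\|\le M$ and
\begin{equation}\label{e:harmonic}
N'=N-[E,E^*].
\end{equation}
Norms and adjoints are taken with respect to $h_s$.
\end{definition}

\begin{prop}\label{p:super}
Let $(\widehat V,\widehat h_s,\widehat E)$ and $(V,h_s,E)$ be harmonic families of
size $M$. Let $\pi:\widehat V\to V$ be a bounded operator, independent of $s$, with
$\pi\widehat E=E\pi$. Then there are unitary maps $U_s:(V,h_0)\to(V,h_s)$ and a Nahm
triple of size $M$ on $(V,h_0)$ such that $G=U_s^{-1}(1-\pi\pi^*)U_s$ is smooth and
satisfies $\Box G\le0$.
\end{prop}

\begin{proof}
We work on the harmonic family $\widehat V\oplus V$, and regard $\pi$ as an operator
on it which commutes with $E$. The solution of $U'=\frac12NU$, $U_0=1$, is block
diagonal and is unitary from $h_0$ to $h_s$. For a family $T$ we have
\[
(U^{-1}TU)'=U^{-1}\big(T'-\tfrac12[N,T]\big)U .
\]
Replace every operator $T$ by $U^{-1}TU$. Then
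\[
N'=N-[E,E^*],\qquad E'=E-\tfrac12[N,E],\qquad\pi'=-\tfrac12[N,\pi].
\]
Write $E=A_1+iA_2$ with $A_1$, $A_2$ self-adjoint, and put $A_3=N/2$. The first two
equations are \eqref{e:nahm}. We also have $\pi'=-\delta_3\pi$ and
$(\delta_1+i\delta_2)\pi=0$. Applying $\delta_1-i\delta_2$ to the last equation gives
$-i[\delta_1,\delta_2]\pi=(\delta_1^2+\delta_2^2)\pi$. Hence
\[
\pi''=-[A_3',\pi]+\delta_3^2\pi
=-\delta_3\pi-i[\delta_1,\delta_2]\pi+\delta_3^2\pi=\pi'+\cL\pi,
\]
that is, $\Box\pi=0$. Since $\delta_j(\pi^*)=-(\delta_j\pi)^*$, formula
\eqref{e:leibniz} gives
\[
\Box(\pi\pi^*)=2\pi'\pi'^*+2\sum_j(\delta_j\pi)(\delta_j\pi)^*\ge0 .
\]
It remains to restrict to the block $V$.
\end{proof}

\begin{prop}\label{p:harnack}
For all $M\ge1$ and $\varepsilon>0$ there is $C=C(M,\varepsilon)\ge1$ with the
following property. Take a Nahm triple of size $M$ and a bounded $C^2$ family
$G(s)\ge0$ $(s\ge0)$ with $\Box G\le0$. Let $S\ge0$, $\kappa>0$ and
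$p=C^{-1}e^{-\varepsilon S}$. Then
\[
\rk\mathbf 1_{[p\kappa/2,\infty)}\big(G(S)\big)\ge
\frac p2\,\rk\mathbf 1_{[\kappa,\infty)}\big(G(0)\big).
\]
\end{prop}

\begin{remark}
The point is that $C$ does not depend on $\dim\cH$. We shall compare $G$ with the
solution of $\Box\rho=0$ that starts from a projection of rank one. This solution
spreads out as $s$ grows. It can produce much entropy only where the triple is not
stationary, and the total amount of non stationarity that it meets is bounded.
\end{remark}

We need three lemmas. In the first one, the $A_j$ may be any bounded continuous
families of self-adjoint operators.

\begin{lem}\label{l:max}
Let $I=[s_0,s_1]$ or $I=[s_0,\infty)$. Let $G$ be a bounded self-adjoint $C^2$ family
on $I$ with $\Box G\le0$. If $G\ge0$ at the finite endpoints of $I$, then $G\ge0$.
\end{lem}

\begin{proof}
For $\eta>0$ put $G_\eta=G+\eta e^{s/2}$, so that
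$\Box G_\eta\le-\eta e^{s/2}/4$. Suppose that the infimum $m$ of the spectra of the
$G_\eta(s)$ is negative. It is attained at an interior point $s_*$. Put
$J=G_\eta-m\ge0$ and choose unit vectors $z_k$ with $J(s_*)z_k\to0$. Passing to a
subsequence, we may assume that $\langle J'(s_*)z_k,z_k\rangle\to a$ and
$\langle J''(s_*)z_k,z_k\rangle\to b$. Taylor's formula and $J\ge0$ give
$ah+bh^2/2+o(h^2)\ge0$ as $h\to0$. So $a=0$ and $b\ge0$. Moreover, at $s_*$,
\begin{equation}\label{e:Lpos}
\langle(\cL J)z,z\rangle=2\sum_j\big(\operatorname{Re}\langle Jz,A_j^2z\rangle
-\langle JA_jz,A_jz\rangle\big),
\end{equation}
which is at most $o(1)$ for $z=z_k$. Thus
$\liminf\langle(\Box J)(s_*)z_k,z_k\rangle\ge0$, a contradiction. Hence
$G_\eta\ge0$, and we let $\eta\to0$.
\end{proof}

We shall often use the following fact. If $u$ and $f$ are bounded on $[0,\infty)$ and
$u''-u'=f$, then
\begin{equation}\label{e:green}
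u'(s)=-\int_s^\infty e^{s-v}f(v)\,dv .
\end{equation}
For a unit vector $x$, we denote by $xx^*$ the projection onto $\mathbb Cx$. For a
Nahm triple we put
\[
D=\sum_j(A_j')^2 .
\]
The constants $C_1,C_2,\dots$ below depend only on $M$.

\begin{lem}\label{l:rho}
Take a Nahm triple of size $M$, a unit vector $x\in\cH$ and $s_0\ge0$. There is a
unique bounded self-adjoint solution $\rho=\rho_{x,s_0}$ of $\Box\rho=0$ on
$[s_0,\infty)$ with $\rho(s_0)=xx^*$. It has the following properties.
\begin{enumerate}
\item[$(i)$] Each $\rho(s)$ is a state, $\rho$ is $C^2$ in the trace norm, and
$\|\rho'\|_1\le12M^2$.
\item[$(ii)$] There is a closed subspace $\cH_x$, invariant under all $A_j(s)$ with
$s\ge s_0$ and containing the ranges of all $\rho(s)$, and an isometric embedding
$\cH_x\subset\cF$ sending $x$ to the unit vector $1\in\mathbb C^{8^0}$, such that
\begin{align}
\|[Q_mA_j(s)Q_m,\cN]\|&\le C_1(1+s-s_0)^2\qquad\text{for all }m,\label{e:comm}\\
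\tr\big(\rho(s)\cN^2\big)&\le C_2(1+s-s_0)^{10}.\label{e:moment}
\end{align}
Here the operators are restricted to $\cH_x$ and extended by zero to $\cF$.
\item[$(iii)$] $\displaystyle\int_{s_0}^\infty\tr(\rho D)\,ds\le C_3$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $s_0=0$. Uniqueness follows from Lemma \ref{l:max}.

\textbf{Step 1: the embedding.}
For a dyadic rational $q\ge0$, let $r\ge0$ be the least integer with
$2^rq\in\mathbb Z$. Call $A_j(q)$ a letter of weight $r+\lceil q\rceil+1$. There are
at most $3\cdot2^w$ letters of weight $w$. Since
\[
\Big(1-\sum_{w\ge1}3\cdot2^wz^w\Big)^{-1}=\frac{1-2z}{1-8z},
\]
there are at most $8^k$ words of total weight at most $k$, the empty word included.
Let $\mathcal A_k$ be the span of the images of $x$ under these words, and let
$\cH_x$ be the closure of $\bigcup\mathcal A_k$. By continuity, $\cH_x$ is invariant
under all $A_j(s)$. We embed $\mathcal A_k\ominus\mathcal A_{k-1}$ in
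$\mathbb C^{8^k}$.

Say that an operator $T$ on $\cF$ has width $w$ if its $(k',k)$ block vanishes for
$|k'-k|>w$. Then $T=\sum_{|d|\le w}T_d$, where $T_d$ raises the degree by $d$ and
$\|T_d\|\le\|T\|$. Hence
\[
\|[Q_mTQ_m,\cN]\|\le w(w+1)\|T\| .
\]
A letter of weight $w$ maps $\mathcal A_k$ into $\mathcal A_{k+w}$ and is
self-adjoint, so it has width $w$. With $q_r=2^{-r}\lfloor2^rs\rfloor$ we have
\[
A_j(s)=A_j(q_0)+\sum_{r\ge1}\big(A_j(q_r)-A_j(q_{r-1})\big).
\]
The $r$-th term has width at most $r+s+2$. Its norm is at most $(M+2M^2)2^{1-r}$ by
\eqref{e:nahm}. Summation gives \eqref{e:comm}.

\textbf{Step 2: finite dimensional approximation.}
Let $\Box_m$ and $\cL_m$ be defined by the compressions of the $A_j$ to
$\mathcal A_m$. By Lemma \ref{l:max}, the linear boundary problem $\Box_m\rho=0$,
$\rho(0)=xx^*$, $\rho(T)=0$ has at most one solution, and hence exactly one. By the
same lemma this solution lies between $0$ and $1$ and increases with $T$. As
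$T\to\infty$ we obtain a bounded positive solution $\rho_m$ on $[0,\infty)$. Its
trace is a bounded solution of $u''=u'$, so it equals $1$.

Put $u=\tr(\rho_m\cN^2)$. This function is bounded, $u(0)=0$, and
$u''-u'=\tr(\rho_m\cL_m(\cN^2))$. For the compressed operators we have
\[
\delta_j^2(\cN^2)=(\delta_j^2\cN)\cN+\cN\delta_j^2\cN+2(\delta_j\cN)^2 .
\]
So \eqref{e:comm} and the Cauchy--Schwarz inequality give
$|u''-u'|\le C_4(1+s)^4(1+\sqrt u)$. Let $b=\sup_s u(s)(1+s)^{-10}$. By
\eqref{e:green}, $|u'|\le C_5(1+\sqrt b)(1+s)^9$. Hence $b\le C_5(1+\sqrt b)$, and
$\rho_m$ satisfies \eqref{e:moment}.

\textbf{Step 3: passage to the limit.}
By \eqref{e:green},
\begin{equation}\label{e:integral}
\rho_m(s)=xx^*-\int_0^s\int_{s'}^\infty e^{s'-v}\cL_m\rho_m(v)\,dv\,ds'.
\end{equation}
In particular $\|\rho_m'\|_1\le12M^2$. By \eqref{e:moment}, Lemma \ref{l:entropy} and
the Arzel\`a--Ascoli theorem, a subsequence converges in the trace norm, locally
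uniformly, to a family of states $\rho$ satisfying \eqref{e:moment}. The compressions
are self-adjoint and bounded, and they converge strongly to $A_j(s)$. So
$\cL_m\rho_m(v)\to\cL\rho(v)$ in the trace norm, and \eqref{e:integral} passes to the
limit. This proves the existence of $\rho$, as well as $(i)$ and $(ii)$.

\textbf{Step 4: the proof of $(iii)$.}
Put $R_j=A_j'-A_j=i[A_k,A_l]$. By \eqref{e:nahm},
\[
R_j'=2R_j+i[R_k,A_l]+i[A_k,R_l]=2R_j+\cL A_j,
\]
so that $\Box A_j=2R_j$. Also $\sum_{j,k}(\delta_kA_j)^2=-2\sum_jR_j^2$. For
$P=\sum_jA_j^2$, formula \eqref{e:leibniz} gives
\[
\Box P=\sum_j\big(2R_jA_j+2A_jR_j+2(A_j')^2+4R_j^2\big)=6D-2P'.
\]
Thus $P''+P'-\cL P=6D$. Since $\tr(\rho\,\cL P)=\tr((\cL\rho)P)$ and $\Box\rho=0$,
\[
\frac d{ds}\tr\big(\rho P'-\rho'P+\rho P\big)=6\tr(\rho D).
\]
By $(i)$, the function being differentiated is bounded in terms of $M$. This proves
$(iii)$.
\end{proof}

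\begin{lem}\label{l:small}
Put $C_0=1+3\log(2M+1)$. For every $\ell\ge1$ there are positive numbers $H$ and
$\eta$, depending only on $M$ and $\ell$, such that every $\rho=\rho_{x,s_0}$ has the
following properties.
\begin{enumerate}
\item[$(i)$] $\ent\rho(s)\le H$ for $s_0\le s\le s_0+\ell$.
\item[$(ii)$] If $\int_{s_0}^{s_0+\ell}\tr(\rho D)\,ds\le\eta$, then
$\ent\rho(s_0+\ell)\le C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part $(i)$ follows from \eqref{e:moment} and Lemma \ref{l:entropy}.

Suppose that $(ii)$ fails for every $\eta$. After translating $s$ and using Lemma
\ref{l:rho}$(ii)$, we get Nahm triples $A_j^\nu$ on $\cF$ and solutions $\rho^\nu$,
all starting at the same $xx^*$. They satisfy \eqref{e:comm} and \eqref{e:moment}
with $s_0=0$, and
\[
\int_0^\ell\tr(\rho^\nu D^\nu)\,ds\to0,\qquad\ent\rho^\nu(\ell)>C_0 .
\]
The $A_j^\nu$ are uniformly bounded and uniformly Lipschitz. So a subsequence
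converges weakly, for every $s$, to a Lipschitz family $A_j(s)$. For a vector $z$ in
one summand of $\cF$, \eqref{e:comm} bounds $\|\cN A_j^\nu(s)z\|$ uniformly in $\nu$.
Hence the convergence is strong. It follows that the $A_j$ satisfy the integrated
form of \eqref{e:nahm}, so they form a Nahm triple, and that $D^\nu\to D$ strongly.
As in Step 3 above, a subsequence of $\rho^\nu$ converges in the trace norm to a
family of states $\rho$ with $\Box\rho=0$ and $\rho(0)=xx^*$. We have
$\tr(\rho D)=0$ on $[0,\ell]$, and $\ent\rho(\ell)\ge C_0$ by Lemma \ref{l:entropy}.

Put $s_*=\ell/2$ and $\mathcal M=(\ker\rho(s_*))^\perp$. Since
$\tr(\rho D)(s_*)=0$, the operators $A_j'(s_*)$ vanish on $\mathcal M$. If
$z\in\ker\rho(s_*)$, the function $\langle\rho(s)z,z\rangle$ has a minimum at $s_*$.
So $\langle(\cL\rho)(s_*)z,z\rangle\ge0$, and \eqref{e:Lpos} shows that
$A_j(s_*)z\in\ker\rho(s_*)$. Hence $\mathcal M$ reduces the $A_j(s_*)$. By uniqueness
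for the differential equation \eqref{e:nahm}, $\mathcal M$ reduces all $A_j(s)$, and
the restrictions $A_j(s)|_{\mathcal M}$ are constant in $s$. By \eqref{e:nahm} these
restrictions satisfy the relations of Lemma \ref{l:su2}.

If a projection $\Pi'$ commutes with all $A_j(s)$, then $\tr(\rho\Pi')$ is a bounded
solution of $u''=u'$, so it is constant. Applied to the projection onto $\mathcal M$,
this gives $x\in\mathcal M$. By Lemma \ref{l:su2}, $x$ lies in a subspace of dimension
at most $(2M+1)^3$ which is invariant under all $A_j(s)$. Applied to the projection
onto this subspace, the same observation shows that it contains the range of
$\rho(\ell)$. Thus $\ent\rho(\ell)\le C_0-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:harnack}]
Fix $\ell\ge\max\{1,C_0/\varepsilon\}$. Take $H$ and $\eta$ from Lemma \ref{l:small},
and put $\gamma=H/\eta$. For a unit vector $x$ define
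\[
v(x,s)=\int_s^\infty\tr(\rho_{x,s}D)\in[0,C_3].
\]
Write $\rho_{x,s}(s+\ell)=\sum p_iy_iy_i^*$ with $p_i>0$ and $y_i$ orthonormal. By
uniqueness,
\begin{equation}\label{e:semigroup}
\rho_{x,s}=\sum_ip_i\,\rho_{y_i,s+\ell}\qquad\text{on }[s+\ell,\infty).
\end{equation}
Hence $v(x,s)=d+\sum p_iv(y_i,s+\ell)$, where
$d=\int_s^{s+\ell}\tr(\rho_{x,s}D)$. Lemma \ref{l:small} gives
$\ent\rho_{x,s}(s+\ell)\le C_0+\gamma d$, whether $d\le\eta$ or $d>\eta$. Therefore
\[
\sum_ip_i\Big(\log\frac1{p_i}+\gamma\,v(y_i,s+\ell)\Big)\le C_0+\gamma\,v(x,s).
\]
So for some $i$ we have
\[
\log\frac1{p_i}\le C_0+\gamma\big(v(x,s)-v(y_i,s+\ell)\big),
\]
and $\rho_{x,s}\ge p_i\rho_{y_i,s+\ell}$ on $[s+\ell,\infty)$ by
\eqref{e:semigroup}.

Start at $s=0$ and repeat this choice $\lfloor S/\ell\rfloor$ times. The terms in $v$
telescope. On the remaining interval, of length less than $\ell$, we use Lemma
\ref{l:small}$(i)$ and the fact that a state $\rho$ has an eigenvalue at least
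$e^{-\ent\rho}$. We find that for every unit vector $x$ there is a unit vector $y$
with
\begin{equation}\label{e:lower}
\rho_{x,0}(S)\ge p\,yy^*,\qquad p=e^{-\gamma C_3-H}e^{-\varepsilon S}.
\end{equation}

Now let $x_1,\dots,x_J$ be orthonormal vectors in the range of
$\mathbf 1_{[\kappa,\infty)}(G(0))$, and put $\rho=\sum_i\rho_{x_i,0}$. Then
$\kappa\rho(0)\le G(0)$ and $\rho(0)\le1$. By Lemma \ref{l:max},
$\kappa\rho(S)\le G(S)$ and $\rho(S)\le1$. By \eqref{e:lower}, $\rho(S)\ge Y$ for a
positive operator $Y$ of rank at most $J$ and trace $pJ$. The eigenvalues of $Y$ are
at most $1$, and those below $p/2$ contribute at most $pJ/2$ to its trace. So at
least $pJ/2$ of them are $\ge p/2$. Since $G(S)\ge\kappa Y$, the proposition follows
from the min-max principle.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Fix $\lambda>0$. We shall construct two harmonic families and a map $\pi$ between
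them such that $1-\pi\pi^*$ is the resolvent $\lambda(\Delta+\lambda)^{-1}$.

\textbf{Step 1: a ray of K\"ahler metrics.}

Put $a=\omega-\omega'\ge0$. For $s\ge0$ define
\[
\omega_s=\omega'+\frac{e^s-1}K\,a,\qquad\alpha_s=\frac{d\omega_s}{ds}=\frac{e^s}K\,a .
\]
Then $\omega_0=\omega'$, and $\omega_S=\omega$ for $S=\log(K+1)$. Since
$a/K\le\omega/K\le\omega'$, we have $0\le\alpha_s\le\omega_s$. The metrics $\omega_s$
are complete, K\"ahler and mutually quasi-isometric. So the space $W$, its topology,
and the closed subspaces $Z$ and $B$ of Lemma \ref{l:decomp} do not depend on $s$.
The inner products on $W$ depend smoothly on $s$. We use the operators $L$,
$\Lambda$, $E$, $N$ of Lemma \ref{l:pointwise}. Note that $L'=E=E'$.

\textbf{Step 2: the space $V=Z/B$ is a harmonic family.}

The forms $\omega_s$ and $\alpha_s$ are closed and bounded. So $L$ and $E$ preserve
$Z$ and $B$, and induce operators $L_V$ and $E_V$ on $V$ with $L_V'=E_V=E_V'$. Give
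$V$ the quotient inner products $h_s$, which depend smoothly on $s$. For fixed $s$,
identify $V$ with $Z\ominus B$, and let $P$ be the orthogonal projection of $W$ onto
this space. Then $E_V=PEP$.

Let $x_s$ be the representative of minimal norm of a fixed class in $V$. Then
$x_s'\in B$ is orthogonal to $x_s$. So Lemma \ref{l:pointwise} gives
\[
\frac d{ds}\|x_s\|_s^2=-\langle Nx_s,x_s\rangle_s .
\]
Hence the operator $N_V$ attached to $h_s$ is $PNP$. In particular $\|E_V\|\le n$ and
$\|N_V\|\le n$.

By Lemma \ref{l:decomp}$(ii)$, $P$ commutes with $L$ and $\Lambda$. Put
$\Lambda_V=L_V^*=P\Lambda P$. Compressing the identities of Lemma \ref{l:pointwise},
we get
\[
N_V=[E_V,\Lambda_V],\qquad[N_V,\Lambda_V]=-2E_V^* .
\]
For any smooth family of operators $T$ on $V$, differentiation of
$h_s(Tx,y)=h_s(x,T^*y)$ gives $(T^*)'=(T')^*+[N_V,T^*]$. Taking $T=L_V$ we obtain
$\Lambda_V'=E_V^*-2E_V^*=-E_V^*$. Consequently
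\[
N_V'=[E_V',\Lambda_V]+[E_V,\Lambda_V']=N_V-[E_V,E_V^*].
\]
Thus $(V,h_s,E_V)$ is a harmonic family of size $n$.

\textbf{Step 3: a second harmonic family, obtained by adding an elliptic curve.}

Let $\mathbb E$ be an elliptic curve and $\chi$ be a nontrivial unitary character of
the group $\mathbb E$. Then $\zeta=\chi^{-1}\partial\chi$ is a nonzero constant
$(1,0)$-form, and $\db\chi=-\chi\bar\zeta$. Choose the flat K\"ahler metric
$\omega_{\mathbb E}$ for which $|\zeta|^2=\lambda$. Let $e$ be the positive multiple
of $\chi$ of $L^2$ norm one.

On $X\times\mathbb E$ take the metrics $\omega_s+\omega_{\mathbb E}$ and the
pull-back of $F$. We denote the corresponding objects by a hat, and we consider only
the closed subspace $\widehat W$ of forms
\begin{equation}\label{e:hatW}
e\,\big(y_0+\zeta\wedge y_1+\bar\zeta\wedge y_2+\zeta\wedge\bar\zeta\wedge y_3\big),
\qquad y_i\in W .
\end{equation}
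This is the $\chi$-eigenspace of the translations of $\mathbb E$, so all the operators
considered above preserve it. The four terms of \eqref{e:hatW} are orthogonal, and
$\widehat\Delta$ acts on each $y_i$ as $\Delta+\lambda$. Lemma \ref{l:decomp} and
Step 2 apply to $\widehat W$ without change. They show that
$\widehat V=\widehat Z/\widehat B$ is a harmonic family of size $n$.

The classes $[\widehat\partial(ey)]$ with $y\in\cD$ are dense in $\widehat V$.
Indeed, in the formulas
\[
e\,\zeta\wedge w=\widehat\partial(ew)-e\,\partial w,\qquad
e\,\bar\zeta\wedge w=-\widehat\db(ew)+e\,\db w
\]
we may first take $w=y_1+\bar\zeta\wedge y_3$ and then $w\in\cD$. This shows that a
form \eqref{e:hatW} with $y_i\in\cD$ is congruent to some $ey$, $y\in\cD$, modulo
$\widehat\partial$- and $\widehat\db$-images of such forms. The operator
$\widehat\partial$ maps these images into $\widehat B$.

\textbf{Step 4: the map $\pi$ and the resolvent.}

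Fix $s$. For $y\in\cD$ we have
\[
\widehat\partial\,\widehat\db(ey)=e\,\big(\partial\db y+\zeta\wedge\db y
+\bar\zeta\wedge\partial y-\zeta\wedge\bar\zeta\wedge y\big).
\]
Put $T=(\Delta+\lambda)^{-1/2}$. By Lemma \ref{l:decomp}$(iii)$ for $\widehat W$,
\[
\|[\widehat\partial(ey)]\|^2=\|T\partial\db y\|^2+\lambda\|T\db y\|^2
+\lambda\|T\partial y\|^2+\lambda^2\|Ty\|^2=\|R^{1/2}y\|^2 .
\]
Here, in terms of the decomposition in Lemma \ref{l:decomp}$(i)$,
\[
R=\begin{cases}
\Delta+\lambda&\text{on }W_1,\\
\lambda&\text{on }\sigma W_1\oplus\tau W_1,\\
\lambda^2(\Delta+\lambda)^{-1}&\text{on }\sigma\tau W_1\oplus\ker\Delta .
\end{cases}
\]
The operator $R$ is injective, $R\le\Delta+\lambda$, and $\cD$ is a core for
$\Delta^{1/2}$. So $R^{1/2}\cD$ is dense in $W$. By Step 3,
$[\widehat\partial(ey)]\mapsto R^{1/2}y$ extends to a unitary map
$\widehat V\to W$. Recall that $[\partial y]\mapsto\Delta^{1/2}\Pi y$ extends to a
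unitary map $V\to W_1$. Under these two identifications, the assignment
\[
\pi:[\widehat\partial(ey)]\longmapsto[\partial y]\qquad(y\in\cD)
\]
becomes $\Delta^{1/2}(\Delta+\lambda)^{-1/2}\Pi$. In particular it is well defined,
and it extends to a contraction $\pi:\widehat V\to V$.

The definition of $\pi$ does not involve $s$. Since $a$ is closed, $\pi$ commutes
with $a\wedge\bullet$. For every $s\ge0$ we have shown that
\begin{equation}\label{e:resolvent}
1-\pi\pi^*\ \text{ is unitarily equivalent to }\
\lambda(\Delta_{\omega_s}+\lambda)^{-1}\big|_{W_1},
\end{equation}
where $W_1$ is taken with respect to $\omega_s$.

\textbf{Step 5: the end of the proof of Theorem \ref{t:main}.}

Proposition \ref{p:super} gives a Nahm triple of size $n$ and a smooth family $G(s)$,
unitarily equivalent to \eqref{e:resolvent}, with $0\le G\le1$ and $\Box G\le0$.
Apply Proposition \ref{p:harnack} with $M=n$, $\kappa=1/2$ and $S=\log(K+1)$, so that
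$p^{-1}=C(K+1)^\varepsilon$. By \eqref{e:resolvent} and Lemma \ref{l:decomp}$(i)$,
\[
4\rk\mathbf 1_{[1/2,\infty)}(G(0))=\nu_{\omega'}(\lambda),\qquad
4\rk\mathbf 1_{[p/4,\infty)}(G(S))\le\nu_\omega(4\lambda/p).
\]
Hence
\[
\nu_{\omega'}(\lambda)\le\frac2p\,\nu_\omega\Big(\frac{4\lambda}p\Big).
\]
Since $K+1\le2K$, this is \eqref{e:main}, with a constant depending only on $n$ and
$\varepsilon$. If $X$ is compact, the last assertion follows by taking
$\lambda=\lambda_1(\omega')$. The proof of Theorem \ref{t:main} is complete.

\textbf{Step 6: the proofs of the corollaries.}

Under the assumption of Corollary \ref{c:dbar}, \eqref{e:main} shows that
$\Delta_{\omega'}$ has no spectrum in $(0,\lambda_0/(CK^\varepsilon))$. The form
$u=\db^*\Delta_{\omega'}^{-1}g$ solves $\db u=g$, and
$\|u\|^2=\langle\Delta_{\omega'}^{-1}g,g\rangle$. This proves Corollary
\ref{c:dbar}.

For Corollary \ref{c:adiabatic}, note that
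$t(\beta+\omega)\le\beta+t\omega\le\beta+\omega$. By Weyl's law,
$\nu_{\beta+\omega}(\lambda)\le C\lambda^n$ for all $\lambda>0$. So \eqref{e:main}
gives $\nu_{\beta+t\omega}(\lambda)\le C't^{-(n+1)\varepsilon}\lambda^n$. We take
$\lambda=\lambda_j(\beta+t\omega)$ and rename $\varepsilon$.

For Corollary \ref{c:singular}, let $\beta$ be the pull-back of the Fubini--Study
form and $\omega$ be a K\"ahler metric on $X$. The form $\beta$ is real analytic and
is positive definite over $V_{\rm reg}$. By the \L ojasiewicz inequality there are
$c\in(0,1]$ and $k\ge1$ such that $\beta\ge cr^k\omega$ on $\mu^{-1}(V_r)$. Put
$t=cr^k$. On $\mu^{-1}(V_r)$ we have $\beta\le\beta+t\omega\le2\beta$, so the norms
defined there by $\beta$ and $\beta+t\omega$ agree up to a factor depending only on
the dimension. It remains to apply Corollary \ref{c:dbar} to $\mu^*g$ and the metrics
$\beta+t\omega\le\beta+\omega$, with $\varepsilon/k$ in place of $\varepsilon$.
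\qed

\end{document}
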